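\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
{\theorembodyfont{\rm}\newtheorem{rem}{Remark}[section]}
\numberwithin{equation}{section}
\def\qs{$\quad\square$}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\o{\otimes}
\def\A{\mathcal A}
\def\O{\mathcal O}
\def\Osh{\mathcal O^{\rm sh}}
\def\bY{\mathbf Y}
\def\bH{\mathbf H}
\def\cR{\check R}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\hgt{\operatorname{ht}}

\begin{document}

\title{Associators and braiding for shifted Yangians of simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Shifted Yangians}

Let $\g$ be a finite dimensional simple complex Lie algebra. For each
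coweight $\mu$ of $\g$ there is an algebra $Y_\mu$, called the shifted
Yangian. It is given by Drinfeld's current presentation \cite{D} of the
Yangian $Y_0=Y(\g)$, except that the $i$-th Cartan current begins with
$u^{\langle\mu,\alpha_i\rangle}$ instead of $1$. These algebras arose from
finite $W$-algebras \cite{BK} and from slices in the affine Grassmannian
\cite{KWWY}. Their quotients include the quantized Coulomb branches of
quiver gauge theories of finite type \cite{BFN}.

The Hopf structure of $Y(\g)$ is replaced by a family of homomorphisms
$\Delta:Y_{\mu+\nu}\to Y_\mu\o Y_\nu$. Thus the direct sum $\Osh$ of the
categories $\O$ of all the algebras $Y_\mu$ has a tensor product.

\subsection{The associativity problem}

The maps $\Delta$ are not coassociative. This raises the question whether
$\Osh$ is a monoidal category, or even whether $(U\o V)\o W$ and
$U\o(V\o W)$ are always isomorphic. The earlier results are the following.

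In 2016, Finkelberg, Kamnitzer, Pham, Rybnikov and Weekes \cite{FKPRW}
constructed the maps $\Delta$. They proved coassociativity when the middle
coweight is antidominant, and observed that it fails in general.

In 2021, Hernandez and Zhang \cite{HZ} studied the category $\Osh$. Its
Grothendieck ring is associative and commutative by the theory of
$q$-characters. They also constructed R-matrices for special pairs of
modules.

In 2023, Zhang \cite{Z1} constructed associators for triples whose middle
module is one dimensional. They are given by his Theta series, which have
further applications to R-matrices \cite{Z1,Z2}.

For the ordinary Yangian no associator is needed. In this case a
meromorphic braiding on finite dimensional modules was constructed by
Gautam, Toledano Laredo and Wendlandt \cite{GTL,GTLW}.

As far as we know, the associativity problem has remained open outside these
cases.

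\subsection{Description of the paper}

We solve this problem for every $\g$ and all coweights. We construct a
universal element $\Phi$ in a completion of $Y_\lambda\o Y_\mu\o Y_\nu$
which intertwines the two iterated coproducts and satisfies the pentagon
equation. Hence $\Osh$ is a monoidal category. We then construct a
meromorphic braiding for arbitrary pairs of objects of $\Osh$, and prove the
hexagon equations with the associator $\Phi$.

The method is the one by which Etingof, Schedler and Schiffmann \cite{ESS},
building on \cite{ABRR,JKOS}, quantized the Belavin--Drinfeld r-matrices.
One defines the desired element as the unique solution of a triangular linear
equation, which is solvable thanks to an auxiliary parameter. Other
identities are then obtained by applying operators which commute with this
equation and invoking uniqueness. For us the equation says that $\Phi$
intertwines a single Cartan element, and the parameter $s$ is a spectral
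shift. The solution is at first a Laurent series in $s^{-1}$. The main point
is that it turns out to be a polynomial, so that we may put $s=0$.

\begin{rem}
For two tensor factors and the ordinary Yangian, the equation that we use is
the one which defines the lower triangular part of the R-matrix in
\cite{GTLW}. The factorization of the braiding in Section \ref{brs} follows
that paper, and its abelian factor is adapted from \cite{KT,GTL}.
\end{rem}

\begin{rem}
We do not treat shifted quantum affine algebras, and we make no claim about
duals in $\Osh$.
\end{rem}

\subsection{Contents}

Section \ref{sys} recalls shifted Yangians and their coproducts.

Section \ref{cons} constructs the associator and states the main theorem.

Section \ref{pfs} contains the proof of the main theorem.

Section \ref{brs} constructs the braiding.

Section \ref{exs} gives two examples.

\section{Shifted Yangians and their coproducts}\label{sys}

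\subsection{Notation}

Let $\alpha_i$, $i\in I$, be the simple roots of $\g$. Put
$b_{ij}=(\alpha_i,\alpha_j)$ and $d_{ij}=b_{ij}/2$, where short roots have
square length $2$. Let $Q_+$ be the monoid generated by the simple roots and
$\hgt$ the height function. We write $\beta>0$ for
$\beta\in Q_+\setminus\{0\}$. For a coweight $\mu$ put
$\mu_i=\langle\mu,\alpha_i\rangle$. We call $\mu$ antidominant if all
$\mu_i\le0$, and strictly antidominant if all $\mu_i<0$.

The algebra $Y_\mu$ has generators $x^\pm_{i,n}$ ($n\ge0$) and $\xi_{i,p}$
($p\in\Z$). They satisfy the usual Serre relations and
\begin{gather*}
[\xi_{i,p},\xi_{j,q}]=0,\qquad
[x^+_{i,m},x^-_{j,n}]=\delta_{ij}\xi_{i,m+n},\\
[\xi_{i,p+1},x^\pm_{j,n}]-[\xi_{i,p},x^\pm_{j,n+1}]
=\pm d_{ij}(\xi_{i,p}x^\pm_{j,n}+x^\pm_{j,n}\xi_{i,p}),\\
[x^\pm_{i,m+1},x^\pm_{j,n}]-[x^\pm_{i,m},x^\pm_{j,n+1}]
=\pm d_{ij}(x^\pm_{i,m}x^\pm_{j,n}+x^\pm_{j,n}x^\pm_{i,m}),\\
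\xi_{i,-\mu_i-1}=1,\qquad \xi_{i,p}=0\quad\text{for }p<-\mu_i-1 .
\end{gather*}
It is graded by the root lattice, with $x^\pm_{i,n}$ of weight
$\pm\alpha_i$. Let $Y^+$, $Y^-$, $Y^0$ be the unital subalgebras generated by
the $x^+$, the $x^-$ and the $\xi$. Let $Y^{\ge}$, $Y^{\le}$ be generated by
$Y^0$ together with $Y^+$, $Y^-$ respectively. A subscript on one of these
subalgebras denotes a weight component.

Define $t_{i,k}\in Y^0$ by
\[
\xi_i(u):=\sum_p\xi_{i,p}u^{-p-1}
=u^{\mu_i}\exp\Bigl(\sum_{k\ge0}t_{i,k}u^{-k-1}\Bigr),
\]
and put $\partial x^\pm_{j,n}=x^\pm_{j,n+1}$. The relations give
\begin{equation}\label{adxi}
\xi_i(u)\,x^\pm_{j,n}\,\xi_i(u)^{-1}
=\Bigl(\frac{u-\partial+d_{ij}}{u-\partial-d_{ij}}\Bigr)^{\pm1}x^\pm_{j,n}.
\end{equation}
Let $H_k=\sum_ic_it_{i,k}$, where $\sum_ic_ib_{ij}=1$ for all $j$. Taking
the logarithm of \eqref{adxi}, we find that $\ad H_0$ multiplies an element
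by the height of its weight, and that
\begin{equation}\label{H12}
[H_1,x^\pm_{j,n}]=\pm x^\pm_{j,n+1},\qquad
[H_2,x^\pm_{j,n}]=\pm(x^\pm_{j,n+2}+\kappa_jx^\pm_{j,n}),
\end{equation}
where $\kappa_j=\sum_ic_ib_{ij}^3/12$. In particular, $Y_\mu$ is generated by
$Y^0$ and the $x^\pm_{i,0}$.

The spectral shift $\tau_s:Y_\mu\to Y_\mu[s]$ is the homomorphism given by
$\tau_sx^\pm_{i,n}=(\partial+s)^nx^\pm_{i,0}$ and
$\tau_s\xi_i(u)=\xi_i(u-s)$. Modulo scalars,
\begin{equation}\label{tauH}
\tau_sH_1\equiv H_1+sH_0,\qquad \tau_sH_2\equiv H_2+2sH_1+s^2H_0 .
\end{equation}

\subsection{The coproducts}

For antidominant $\zeta,\eta$, the shift homomorphism
$\iota_{\zeta,\eta}:Y_\mu\to Y_{\mu+\zeta+\eta}$ is defined by
\[
x^+_{i,n}\mapsto x^+_{i,n-\zeta_i},\qquad
x^-_{i,n}\mapsto x^-_{i,n-\eta_i},\qquad
\xi_{i,p}\mapsto\xi_{i,p-\zeta_i-\eta_i}.
\]
It sends $t_{i,k}$ to $t_{i,k}$. For a positive root $\gamma$, let
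$x^\pm_\gamma\in Y^\pm$ be the image of a root vector of $\g$, written as a
Lie polynomial in the $x^\pm_{i,0}$. We normalize these vectors so that
$(x^+_\gamma,x^-_\gamma)=1$ in $\g$ and $x^\pm_{\alpha_i}=x^\pm_{i,0}$.

The following theorem is from \cite[Sections 3, 4]{FKPRW}; see
\cite[Section 2]{HZ} for arbitrary type and the present notation.

\begin{thm}\label{fk}
The shift homomorphisms are injective, and the $x^\pm_{i,n}$ are linearly
independent. There are weight preserving homomorphisms
$\Delta=\Delta_{\mu,\nu}:Y_{\mu+\nu}\to Y_\mu\o Y_\nu$ with the following
properties.

(i) $\Delta_{\mu+\zeta,\nu+\eta}\circ\iota_{\zeta,\eta}
=(\iota_{\zeta,0}\o\iota_{0,\eta})\circ\Delta_{\mu,\nu}$.

(ii) If $\mu,\nu$ are strictly antidominant, then
$\Delta x^+_{i,0}=x^+_{i,0}\o1$, $\Delta x^-_{i,0}=1\o x^-_{i,0}$, and
\[
\Delta t_{i,1}=t_{i,1}\o1+1\o t_{i,1}
-\sum_{\gamma}(\alpha_i,\gamma)\,x^-_\gamma\o x^+_\gamma .
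\]

(iii) If $\mu$ is antidominant, then
$(\Delta_{\lambda,\mu}\o1)\Delta_{\lambda+\mu,\nu}
=(1\o\Delta_{\mu,\nu})\Delta_{\lambda,\mu+\nu}$.
\end{thm}

The map $\iota_{\zeta,0}$ restricts to an isomorphism on $Y^{\le}$ which
fixes each $x^-_{i,n}$. Any two coweights have a common shift, so we may
identify the subalgebras $Y^-$ of all the $Y_\mu$. We identify the $Y^+$ in
the same way, using $\iota_{0,\eta}$. These identifications respect $\tau_s$
and $\ad H_1$. Put
\[
r=-\sum_\gamma\hgt(\gamma)\,x^-_\gamma\o x^+_\gamma\ \in\ Y^-\o Y^+ .
\]

The next lemma is essentially known \cite{HZ,Z1}. We include a proof, since
we need its precise form.

\begin{lemma}\label{shape}
For all $\mu,\nu$ one has $\Delta H_1=H_1\o1+1\o H_1+r$, and
\begin{align}
\Delta x^+_{i,n}&\in x^+_{i,n}\o1+\sum_{m\ge0}\xi_{i,n-m-1}\o x^+_{i,m}
+\sum_{\beta>0}Y^{\le}_{-\beta}\o Y^+_{\beta+\alpha_i},\label{dxp}\\
\Delta x^-_{i,n}&\in 1\o x^-_{i,n}+\sum_{m\ge0}x^-_{i,m}\o\xi_{i,n-m-1}
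+\sum_{\beta>0}Y^-_{-\beta-\alpha_i}\o Y^{\ge}_{\beta},\label{dxm}\\
\Delta\xi_{i,p}&\in\sum_{p'+p''=p-1}\xi_{i,p'}\o\xi_{i,p''}
+\sum_{\beta>0}Y^{\le}_{-\beta}\o Y^{\ge}_\beta .\label{dxi}
\end{align}
\end{lemma}

{\it Proof.} First let $\mu,\nu$ be strictly antidominant. Then
$\xi_{i,p}=0$ for $p<0$, so Theorem \ref{fk}(ii) gives the formula for
$\Delta H_1$, and \eqref{dxp}, \eqref{dxm} for $n=0$. To pass from $n$ to
$n+1$, apply $\pm\ad\Delta H_1$. The term $-x^-_{i,0}\o x^+_{i,0}$ of $r$,
bracketed with the leading term, gives the new summand with $m=0$. The
operator $\pm\ad(H_1\o1+1\o H_1)$ gives the new leading term and the summands
with $m>0$. All other brackets lie in the last sum. Formula \eqref{dxi}
follows from $\xi_{i,p}=[x^+_{i,p},x^-_{i,0}]$, $p\ge0$.

In general, choose $\zeta,\eta$ so that $\mu+\zeta$ and $\nu+\eta$ are
strictly antidominant. The injective map $\iota_{\zeta,0}\o\iota_{0,\eta}$
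restricts to an isomorphism on $Y^{\le}\o Y^{\ge}$, and carries each formula
to the corresponding one for $\mu+\zeta,\nu+\eta$. \qs

We record three consequences.

(a) For $y\in Y^-$, the element $\Delta y$ lies in $Y^-\o Y_\nu$. It equals
$1\o y$ plus terms whose first factor has nonzero weight. By Theorem
\ref{fk}(i), it does not depend on $\mu$.

(b) For $y\in Y^+$, the element $\Delta y$ lies in $Y_\mu\o Y^+$. It equals
$y\o1$ plus terms whose second factor has nonzero weight, and does not depend
on $\nu$.

(c) Let $\varepsilon:Y_0\to\C$ be the counit, so
$\varepsilon(x^\pm_{i,n})=0$ and $\varepsilon(\xi_i(u))=1$. Then
$(\varepsilon\o1)\Delta_{0,\nu}$ and $(1\o\varepsilon)\Delta_{\mu,0}$ are
identity maps.

\subsection{The category $\Osh$}

A $Y_\mu$-module belongs to $\O_\mu$ if it is a direct sum of finite
dimensional joint eigenspaces of the $t_{i,0}$, and its weights lie in a
finite union of sets $\omega-Q_+$. Put $\Osh=\bigoplus_\mu\O_\mu$. The maps
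$\Delta$ define tensor products $\O_\mu\times\O_\nu\to\O_{\mu+\nu}$. For
$a\in\C$ we denote by $V(a)$ the pullback of $V$ by $\tau_a$.

\section{The associator $\Phi$}\label{cons}

\subsection{Completed tensor products}

Let $\bY$ be a tensor product of $N\ge2$ shifted Yangians. We write $y^{(a)}$
for $y$ placed in the $a$-th factor, and $\bH_k=\sum_aH_k^{(a)}$. An element
has {\it bidegree} $(\beta,\beta')$ if its first factor has weight $-\beta$
and its last factor has weight $\beta'$. Let $\widehat\bY$ be the algebra of
formal sums $\sum X_{\beta,\beta'}$ of such elements, with $(\beta,\beta')$ in
finitely many translates of $Q_+\times Q_+$.

We call $X\in\widehat\bY$ {\it unipotent} if it has total weight zero, is
supported on $Q_+\times Q_+$, and has $X_{0,0}=1$. Unipotent elements form a
group, which acts on tensor products of objects of $\Osh$. Indeed, on a given
vector the last factor allows only finitely many $\beta'$. The middle factors
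receive the weight $\beta-\beta'$, so they then allow only finitely many
$\beta$.

Put $\sigma_s=\tau_s\o1\o\dots\o1\o\tau_{-s}$. We call $A\in\bY$
{\it admissible} if $A-H_1^{(1)}-H_1^{(N)}$ has its first factors in $Y^-$ and
its last factors in $Y^+$. By (a) and (b), the image of $H_1$ under any
iterated coproduct is admissible.

\begin{lemma}\label{uniq}
If $A$ is admissible and $A'\in\bY$, there is at most one unipotent $X$ with
$A'X=XA$.
\end{lemma}

{\it Proof.} It suffices to show that a unipotent $X$ commuting with $A$
equals $1$. Otherwise, let $X_{\beta,\beta'}$ be a nonzero component of $X-1$
with $m=\hgt\beta+\hgt\beta'$ minimal. It commutes with $A_{0,0}$, which is
$H_1^{(1)}+H_1^{(N)}$ plus an element of the middle factors. Applying
$\sigma_s$ and using \eqref{tauH}, we get
\[
(-ms+\ad A_{0,0})\,\sigma_sX_{\beta,\beta'}=0 .
\]
Since $m>0$, the leading coefficient of the nonzero polynomial
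$\sigma_sX_{\beta,\beta'}$ vanishes, which is absurd. \qs

\subsection{The construction of the associator}

Now let $\bY=Y_\lambda\o Y_\mu\o Y_\nu$, and consider the homomorphisms
\[
D_L=(\Delta\o1)\Delta,\qquad D_R=(1\o\Delta)\Delta
\]
from $Y_{\lambda+\mu+\nu}$ to $\bY$. We enlarge $\widehat\bY$ by allowing each
component to be a Laurent series in $s^{-1}$. On this space we define
operators
\[
\A_yX=\sigma_s(D_Ry)\,X-X\,\sigma_s(D_Ly),\qquad y\in Y_{\lambda+\mu+\nu}.
\]
They satisfy $[\A_y,\A_z]=\A_{[y,z]}$. The equation $\A_{H_1}X=0$ will play
the role of the modified ABRR equation of \cite{ESS}. Define the finite sums
\begin{equation}\label{phi}
\varphi_i=\sum_{a,b\ge0}x^-_{i,a}\o\xi_{i,-a-b-2}\o x^+_{i,b}.
\end{equation}

\begin{prop}\label{exist}
The equation $\A_{H_1}\Phi(s)=0$ has a unique solution
$\Phi(s)=\sum_{\beta,\beta'\in Q_+}\Phi_{\beta,\beta'}(s)$ of total weight
zero with $\Phi_{0,0}(s)=1$. Moreover:

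1) $\Phi_{\beta,\beta'}(s)\in(Y^-_{-\beta}\o Y_\mu\o Y^+_{\beta'})((s^{-1}))$,
and it does not depend on $\lambda$ and $\nu$;

2) $\Phi_{\beta,0}(s)=\Phi_{0,\beta}(s)=0$ for $\beta>0$;

3) $\Phi_{\alpha_i,\alpha_j}(s)=\delta_{ij}\sigma_s(\varphi_i)$.
\end{prop}

{\it Proof.} We have $D_LH_1=\bH_1+K_L$ and $D_RH_1=\bH_1+K_R$, where
\[
K_L=r\o1+(\Delta\o1)r,\qquad K_R=1\o r+(1\o\Delta)r .
\]
By (a) and (b), these elements lie in $Y^-\o Y_\mu\o Y^+$, do not depend on
$\lambda,\nu$, and have no component of bidegree $(0,0)$. In bidegree
$(\beta,\beta')$ the equation reads
\begin{equation}\label{rec}
\bigl(-(\hgt\beta+\hgt\beta')s+\ad\bH_1\bigr)\Phi_{\beta,\beta'}(s)
=\bigl(\Phi(s)\,\sigma_sK_L-\sigma_sK_R\,\Phi(s)\bigr)_{\beta,\beta'} .
\end{equation}
The right side involves only lower components of $\Phi(s)$. For
$(\beta,\beta')\ne(0,0)$, the operator on the left is inverted by a geometric
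series in $s^{-1}$, which preserves
$(Y^-_{-\beta}\o Y_\mu\o Y^+_{\beta'})((s^{-1}))$. This gives existence,
uniqueness and 1).

The parts of $K_L$ and $K_R$ with $\beta=0$ both equal $1\o r$. Their parts
with $\beta'=0$ both equal $r\o1$. So 2) follows from \eqref{rec} by
induction.

By \eqref{dxp} and \eqref{dxm}, the component of $K_L-K_R$ of bidegree
$(\alpha_i,\alpha_j)$ vanishes for $i\ne j$. For $i=j$ it is
\[
\sum_{b\ge0}x^-_{i,0}\o\xi_{i,-b-1}\o x^+_{i,b}
-\sum_{a\ge0}x^-_{i,a}\o\xi_{i,-a-1}\o x^+_{i,0}.
\]
This equals $[\bH_1,\varphi_i]$, since the sum obtained from \eqref{H12}
telescopes. Applying $\sigma_s$ and using 2), we see that
$\delta_{ij}\sigma_s(\varphi_i)$ solves \eqref{rec}. This proves 3). \qs

\subsection{The main theorem}

\begin{thm}\label{mt}
Each $\Phi_{\beta,\beta'}(s)$ is a polynomial in $s$. For fixed $\beta$ only
finitely many of them are nonzero, and likewise for fixed $\beta'$. The
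unipotent element $\Phi=\Phi(0)$ satisfies
\begin{gather}
D_R(y)\,\Phi=\Phi\,D_L(y),\qquad y\in Y_{\lambda+\mu+\nu},\label{int}\\
(1\o1\o\Delta)(\Phi)\,(\Delta\o1\o1)(\Phi)
=(1\o\Phi)\,(1\o\Delta\o1)(\Phi)\,(\Phi\o1),\label{pent}
\end{gather}
and $(1\o\varepsilon\o1)\Phi=1$ if $\mu=0$. It is the only unipotent element
satisfying \eqref{int}.
\end{thm}

Equation \eqref{pent} takes place in the completed product of four arbitrary
shifted Yangians, and each $\Phi$ in it carries the appropriate coweights.
The theorem is proved in Section \ref{pfs}.

\begin{corr}
The category $\Osh$ is monoidal. Its unit object is the trivial
$Y_0$-module, and its associativity isomorphism
$\Phi_{U,V,W}:(U\o V)\o W\to U\o(V\o W)$ is the action of $\Phi$.
\end{corr}

{\it Proof.} The action of $\Phi$ is invertible and natural, and it is a
module map by \eqref{int}. The pentagon axiom is \eqref{pent}. The unit
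axioms follow from (c) and $(1\o\varepsilon\o1)\Phi=1$. \qs

\section{Proof of the main theorem}\label{pfs}

\subsection{The intertwining property}

\begin{lemma}\label{cart}
One has $\A_y\Phi(s)=0$ for all $y\in Y^0$.
\end{lemma}

{\it Proof.} By Lemma \ref{shape}, both $D_L\xi_i(u)$ and $D_R\xi_i(u)$ are
supported on $Q_+\times Q_+$, with $(0,0)$-component
$\xi_i(u)\o\xi_i(u)\o\xi_i(u)$. Hence $\Xi=\A_y\Phi(s)$ is supported on
$Q_+\times Q_+$ and $\Xi_{0,0}=0$. The operators $\A_y$ and $\A_{H_1}$
commute, so $\A_{H_1}\Xi=0$. The recursion \eqref{rec} now gives $\Xi=0$. \qs

The same description shows that $D_LH_k$ and $D_RH_k$ have
$(0,0)$-component $\bH_k$.

\begin{lemma}\label{gen}
One has $\A_x\Phi(s)=0$ for $x=x^\pm_{i,0}$.
\end{lemma}

{\it Proof.} Let $x=x^+_{i,0}$ and $\Xi=\A_x\Phi(s)$. The components of $\Xi$
have bidegrees $(\beta-\alpha_i,\beta')$ with $\beta,\beta'\in Q_+$. Denote
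them by $\Xi[\beta,\beta']$, use the same notation for $D_Lx$ and $D_Rx$, and
put $k=\hgt\beta$, $l=\hgt\beta'$. We first check the components of small
height directly, and then exclude all others.

The parts of $D_Lx$ and $D_Rx$ with $k=0$ both equal $x\o1\o1$. By
\eqref{dxp} and (b), their parts with $l=0$ both equal $\Delta x\o1$. By
Proposition \ref{exist}, part 2), we get $\Xi[\beta,\beta']=0$ if $k=0$ or
$l=0$.

Let $k=l=1$. By Proposition \ref{exist},
\[
\Xi[\alpha_j,\alpha_{j'}]
=\sigma_s\Bigl((D_Rx-D_Lx)[\alpha_j,\alpha_{j'}]
+\delta_{jj'}[x\o1\o1,\varphi_j]\Bigr).
\]
All terms vanish unless $j=j'=i$. In that case Lemma \ref{shape} gives
\begin{align*}
(D_Rx)[\alpha_i,\alpha_i]&=\sum_{b\ge0}\ \sum_{m\ge0}
\xi_{i,-m-1}\o\xi_{i,m-b-1}\o x^+_{i,b},\\
(D_Lx)[\alpha_i,\alpha_i]&=\sum_{b\ge0}\ \sum_{m\in\Z}
\xi_{i,-m-1}\o\xi_{i,m-b-1}\o x^+_{i,b}.
\end{align*}
The difference is $-\sum_{a,b\ge0}\xi_{i,a}\o\xi_{i,-a-b-2}\o x^+_{i,b}$,
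which cancels $[x\o1\o1,\varphi_i]$. So these components vanish too.

By \eqref{H12} we have $[H_1,[H_1,x]]=[H_2,x]-\kappa_ix$. Since $\A_{H_1}$
and $\A_{H_2}$ annihilate $\Phi(s)$, it follows that
\begin{equation}\label{quad}
\A_{H_1}^2\Xi=\A_{H_2}\Xi-\kappa_i\Xi .
\end{equation}
Suppose that $\Xi\ne0$, and take a nonzero component with $k+l$ minimal. On
it, $\A_{H_1}$ and $\A_{H_2}$ act by $\ad\sigma_s\bH_1$ and
$\ad\sigma_s\bH_2$. Its first factor has height $1-k$ and its last factor has
height $l$. By \eqref{tauH}, the two operators are therefore
\[
(1-k-l)s+O(1)\qquad\text{and}\qquad(1-k+l)s^2+O(s).
\]
The leading coefficient in \eqref{quad} gives $(k+l-1)^2=1-k+l$. For
$k,l\ge1$ this forces $k=l=1$, a contradiction.

For $x=x^-_{i,0}$ the outer factors exchange roles. The components have
bidegrees $(\beta,\beta'-\alpha_i)$. The parts of $D_Lx$ and $D_Rx$ with
$l=0$ both equal $1\o1\o x$, and those with $k=0$ both equal $1\o\Delta x$.
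For $k=l=1$, the only contribution to $D_Rx-D_Lx$ is
\[
\sum_{a,b\ge0}x^-_{i,a}\o\xi_{i,-a-b-2}\o\xi_{i,b}=-[1\o1\o x,\varphi_i].
\]
Finally, $\A_{H_1}^2\Xi=-\A_{H_2}\Xi-\kappa_i\Xi$ gives $(k+l-1)^2=1+k-l$,
which again forces $k=l=1$. \qs

The elements $y$ with $\A_y\Phi(s)=0$ form a subalgebra. So by the two lemmas
this holds for all $y$.

\subsection{Polynomiality}

\begin{lemma}\label{poly}
For each $\beta$, the sum $\Phi_\beta(s)=\sum_{\beta'}\Phi_{\beta,\beta'}(s)$
is finite and polynomial in $s$. The same is true of the sum over $\beta$ for
fixed $\beta'$.
\end{lemma}

{\it Proof.} Since $\Phi(s)$ does not depend on $\lambda$, we may take
$\lambda=0$. The first factor is then the Yangian $Y(\g)$. The elements
$x^\pm_{i,0}$ generate a copy of $\g$ in it, whose adjoint action is locally
finite. A nonzero vector killed by all $\ad x^+_{i,0}$ thus has dominant
weight, and $-\beta$ is not dominant for $\beta>0$. Therefore
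\begin{equation}\label{inj}
y\mapsto\bigl([x^+_{i,0},y]\bigr)_{i\in I}\quad
\text{is injective on }Y^-_{-\beta}\text{ for }\beta>0 .
\end{equation}

We argue by induction on $\hgt\beta$, starting from $\Phi_0(s)=1$. Each of
$\sigma_sD_Lx^+_{i,0}$ and $\sigma_sD_Rx^+_{i,0}$ equals $x^+_{i,0}\o1\o1$
plus a finite sum, polynomial in $s$, whose first factors have weights in
$-Q_+$. In the equation $\A_{x^+_{i,0}}\Phi(s)=0$, take the terms whose first
factor has weight $\alpha_i-\beta$. They express
$[x^+_{i,0}\o1\o1,\Phi_\beta(s)]$ through the $\Phi_\gamma(s)$ with
$\beta-\alpha_i-\gamma\in Q_+$. By induction, this commutator is a finite sum
and is polynomial in $s$.

Now apply \eqref{inj} to the coefficient of each power of $s$ in each
$\Phi_{\beta,\beta'}(s)$. We conclude that the negative powers do not occur,
and that only finitely many $\beta'$ do.

For the second statement, take $\nu=0$ and use $x^-_{i,0}$ in the last factor
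in the same way. \qs

We may now put $s=0$, which gives \eqref{int}. Uniqueness follows from Lemma
\ref{uniq}.

\subsection{The pentagon equation}

By Lemma \ref{poly}, (a) and (b), the five factors in \eqref{pent} are well
defined unipotent elements. For example, $\Phi\o1$ has bidegrees $(\beta,0)$
and is a finite sum in each of them, while $(\Delta\o1\o1)(\Phi)$ is a finite
sum for each weight of the last factor.

Let $A$ and $A'$ be the images of $H_1$ under the iterated coproducts for the
bracketings $((12)3)4$ and $1(2(34))$. By \eqref{int}, each factor in
\eqref{pent} intertwines the images of $H_1$ for two adjacent bracketings.
Hence both sides of \eqref{pent} solve $A'X=XA$. By Lemma \ref{uniq} they are
equal.

If $\mu=0$, then $(1\o\varepsilon\o1)\Phi$ is unipotent, and it commutes with
$\Delta H_1$ by (c). So it equals $1$ by the same lemma. This completes the
proof of Theorem \ref{mt}. \qs

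\section{The braiding}\label{brs}

In this section $U,V,W$ stand for spectral shifts of fixed objects of $\Osh$.
The shifts are generic, that is, their differences avoid a countable set.
Rationality and meromorphy in the shifts are meant on each weight space of
the tensor product, which is finite dimensional.

The operator $\partial=\pm\ad H_1$ acts on the finite dimensional space of
maps between two given weight spaces of a module, and
$x^\pm_{i,n}=\partial^nx^\pm_{i,0}$. Hence
$x^\pm_i(u)=\sum_nx^\pm_{i,n}u^{-n-1}$ is rational on each weight space. So
is $\xi_i(u)$, because its part in negative powers of $u$ is
$[x^+_{i,0},x^-_i(u)]$. For a function $f$ holomorphic near the spectrum of
$\partial$, we have
$f(\partial)x^\pm_{i,0}=\frac1{2\pi\sqrt{-1}}\oint f(u)x^\pm_i(u)\,du$. We
also use this formula when $f$ takes values in operators on another tensor
factor.

\subsection{The two-component twist}

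Let $V$, $W$ have shifts $a$, $b$. Consider the equation
\[
\Delta(H_1)\,J=J\,\bH_1,\qquad J=1+\sum_{\beta>0}J_\beta,
\]
on $V\o W$, with $J_\beta$ of bidegree $(\beta,\beta)$. In this bidegree,
$\ad\bH_1$ is $(b-a)\hgt\beta$ plus an operator independent of $a,b$. So for
generic $a-b$ there is a unique solution $J=J_{V,W}$, and it is rational in
$a-b$. By uniqueness it is natural in $V$ and $W$. The recursion shows that
on each weight space $J_\beta$ is the action of an element of
$Y^-_{-\beta}\o Y^+_\beta$, and that
\begin{equation}\label{J1}
J_{\alpha_i}=(\partial^{(2)}-\partial^{(1)})^{-1}(x^-_{i,0}\o x^+_{i,0}).
\end{equation}

Put $\Delta^J(y)=J^{-1}\Delta(y)J$. The next lemma identifies $\Delta^J$ with
the shifted version of the Drinfeld coproduct.

\begin{lemma}\label{dr}
One has $\Delta^J\xi_i(u)=\xi_i(u)\o\xi_i(u)$ and
\begin{align*}
\Delta^Jx^+_{i,0}&=x^+_{i,0}\o1+\xi_i^{(1)}(\partial^{(2)})\,(1\o x^+_{i,0}),\\
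\Delta^Jx^-_{i,0}&=1\o x^-_{i,0}+\xi_i^{(2)}(\partial^{(1)})\,(x^-_{i,0}\o1).
\end{align*}
\end{lemma}

{\it Proof.} The operator $\Delta^J\xi_i(u)$ commutes with $\bH_1$, so it has
only a component of bidegree $(0,0)$. By \eqref{dxi} this component is
$\xi_i(u)\o\xi_i(u)$. In particular $\Delta^JH_2=\bH_2$.

Let $X$ be a nonzero component of $\Delta^Jx^+_{i,0}$ whose first factor has
weight $\alpha_i-\beta$, and let $k=\hgt\beta$. Then
$(\ad\bH_1)^2X=(\ad\bH_2-\kappa_i)X$. The leading term as $a\to\infty$ gives
$(1-k)^2=1-k$, so $k$ is $0$ or $1$. For $k=0$ we get $x^+_{i,0}\o1$. For
$k=1$ only $\beta=\alpha_i$ contributes, and
\[
X=\sum_{m\ge0}\xi_{i,-m-1}\o x^+_{i,m}+[x^+_{i,0}\o1,J_{\alpha_i}].
\]
The first summand is the polynomial part of $\xi_i^{(1)}(u)$, evaluated at
$u=\partial^{(2)}$ and applied to $1\o x^+_{i,0}$. By \eqref{J1}, the second
is obtained in the same way from the remaining part of $\xi^{(1)}_i(u)$.

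For $x^-_{i,0}$, a component whose first factor has weight $-\beta$ satisfies
$k^2=k$, and the two surviving components are computed in the same way. \qs

On a triple product put
\[
J^L=J_{U\o V,W}\,(J_{U,V}\o1),\qquad J^R=J_{U,V\o W}\,(1\o J_{V,W}).
\]
The cocycle identity for the twist now takes the following form.

\begin{lemma}\label{coc}
One has $\Phi_{U,V,W}\,J^L=J^R$.
\end{lemma}

{\it Proof.} The operator $(J^R)^{-1}\Phi J^L$ commutes with $\bH_1$. By (a)
and (b) it is supported on $Q_+\times Q_+$, with $(0,0)$-component $1$. Let
$a,b,c$ be the three shifts. In bidegree $(\beta,\beta')$, the operator
$\ad\bH_1$ is $(b-a)\hgt\beta+(c-b)\hgt\beta'$ plus an operator independent
of the shifts. It is generically invertible unless $\beta=\beta'=0$, so all
other components vanish. \qs

\subsection{The abelian R-matrix}

Let $q$ be the operator $f(x)\mapsto f(x+\frac12)$. By
\cite[Appendix A]{GTL} (see also \cite{KT}), there are an integer $\ell>0$
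and a symmetric matrix $C$ over $\Z[q^{\pm1}]$ such that the inverse of the
matrix $(q^{b_{ij}}-q^{-b_{ij}})$ is $C/(q^\ell-q^{-\ell})$. Put
\[
g_{ij}(x)=-C_{ij}\Bigl(\frac x\ell\log\ell
+\log\Gamma\Bigl(\frac x\ell+\frac12\Bigr)\Bigr).
\]
These functions are holomorphic in a right half-plane. We have
$g_{ij}=g_{ji}$, the functions $e^{g_{ij}}$ and $g'_{ij}$ are meromorphic on
$\C$, and
\begin{equation}\label{gam}
\sum_i\bigl(g_{ij}(x-d_{ik})-g_{ij}(x+d_{ik})\bigr)=\delta_{jk}\log x .
\end{equation}

On a weight space of a module, put
\[
t_i[f]=\frac1{2\pi\sqrt{-1}}\oint f(v)\,\xi_i(v)^{-1}\xi_i'(v)\,dv,
\]
where the contour is a large circle and $f$ is holomorphic on the closed disc
which it bounds. By \eqref{adxi},
\begin{equation}\label{tf}
[t_i[f],x^\pm_{k,0}]
=\pm\bigl(f(\partial-d_{ik})-f(\partial+d_{ik})\bigr)x^\pm_{k,0}.
\end{equation}
For a $Y_\mu$-module and $u$ outside the disc, we also have
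\begin{equation}\label{tlog}
\exp t_k[\log(u-v)]=\xi_k(u),\qquad
\exp t_k[\log(v-u)]=(-1)^{\mu_k}\xi_k(u).
\end{equation}
Indeed, the two sides have the same logarithmic derivative in $u$ and the
same leading term at infinity.

Let $V\in\O_\mu$. Let $h_\mu$ be the linear combination of the $t_{j,0}$
with $[h_\mu,x^+_{k,0}]=\mu_kx^+_{k,0}$ for all $k$. On a given weight space
of $V\o W$, and for $\operatorname{Re}(a-b)$ large, define
\[
R^0_{V,W}=(1\o e^{\pi\sqrt{-1}\,h_\mu})\,
\exp\sum_{i,j}(t_i\o t_j)[g_{ij}(v-w)].
\]
Here $v$ and $w$ are the integration variables in the two factors. On a joint
generalized eigenspace, $\xi_i^{-1}\xi_i'$ is the sum of a scalar function
with simple poles and integer residues, and a nilpotent rational function
with no residues. So the sum in the exponent is an integer combination of
values of the $g_{ij}$, plus a nilpotent combination of values of their
derivatives. Hence $R^0_{V,W}$ continues to a meromorphic, generically
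invertible function of $(a,b)$.

\begin{lemma}\label{ab}
Let $P$ be the flip. The operator $PR^0_{V,W}$ intertwines the actions by
$\Delta^J$ on $V\o W$ and on $W\o V$. Moreover,
\[
J_{U,V}^{-1}R^0_{U\o V,W}J_{U,V}=R^0_{U,W}R^0_{V,W},\qquad
J_{V,W}^{-1}R^0_{U,V\o W}J_{V,W}=R^0_{U,V}R^0_{U,W}.
\]
\end{lemma}

{\it Proof.} By continuation, we may work in the region where the defining
formulas apply. Clearly $R^0$ commutes with $Y^0\o Y^0$. Formulas
\eqref{gam}, \eqref{tf} and \eqref{tlog} give
\begin{align*}
\Ad R^0\,(x^\pm_{k,0}\o1)&=\xi_k^{(2)}(\partial^{(1)})^{\pm1}(x^\pm_{k,0}\o1),\\
\Ad R^0\,(1\o x^\pm_{k,0})&=\xi_k^{(1)}(\partial^{(2)})^{\mp1}(1\o x^\pm_{k,0}).
\end{align*}
In the second line, the sign from \eqref{tlog} is cancelled by the factor
involving $h_\mu$. Comparing with Lemma \ref{dr}, we get the first statement.
The second holds because $J$ conjugates $\Delta t_i[f]$ to
$t_i[f]\o1+1\o t_i[f]$, and $h_\mu$ is primitive and additive in $\mu$. \qs

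\subsection{The hexagon equations}

\begin{thm}\label{br}
For any objects of $\Osh$ with generic spectral shifts, the operators
\[
\cR_{V,W}=J_{W,V}\,P\,R^0_{V,W}\,J_{V,W}^{-1}:\ V\o W\to W\o V
\]
are natural isomorphisms of modules. They are meromorphic in the shifts and
satisfy
\begin{align*}
\cR_{U\o V,W}&=\Phi_{W,U,V}\,(\cR_{U,W}\o1)\,\Phi_{U,W,V}^{-1}\,
(1\o\cR_{V,W})\,\Phi_{U,V,W},\\
\cR_{U,V\o W}&=\Phi_{V,W,U}^{-1}\,(1\o\cR_{U,W})\,\Phi_{V,U,W}\,
(\cR_{U,V}\o1)\,\Phi_{U,V,W}^{-1}.
\end{align*}
\end{thm}

{\it Proof.} Everything except the two identities follows from Lemma
\ref{ab} and the construction. To prove them, identify each bracketed triple
product with the underlying vector space by means of $J^L$ or $J^R$,
according to the bracketing. By Lemma \ref{coc}, every $\Phi$ becomes the
identity. By naturality of $J$, the maps $\cR\o1$ and $1\o\cR$ become
$PR^0\o1$ and $1\o PR^0$. By Lemma \ref{ab}, the two left hand sides become
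cyclic permutations composed with $R^0_{U,W}R^0_{V,W}$ and
$R^0_{U,V}R^0_{U,W}$. The factors $R^0$ commute with each other, so the right
hand sides become the same operators. \qs

\section{Examples}\label{exs}

We first determine when the associator is trivial.

\begin{prop}
The following are equivalent: (i) $\mu$ is antidominant; (ii) $D_L=D_R$;
(iii) $\Phi=1$.
\end{prop}

{\it Proof.} Theorem \ref{fk}(iii) shows that (i) implies (ii), and
uniqueness shows that (ii) implies (iii). If $\mu_i>0$, then the sum
\eqref{phi} contains the term $x^-_{i,\mu_i-1}\o1\o x^+_{i,0}$. By linear
independence, $\Phi_{\alpha_i,\alpha_i}=\varphi_i\ne0$. \qs

Now let $\g=\mathfrak{sl}_2$, drop the index $i$, and let
$\langle\mu,\alpha\rangle=1$. For $w\in\C$, let $\chi$ be the character of
$Y_\mu$ with $\chi(x^\pm_n)=0$ and $\chi(\xi(u))=u-w$. In this case our
associator reduces to the simplest of the Theta series of \cite{Z1}.

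\begin{prop}
One has $(1\o\chi\o1)\Phi=\exp(x^-_0\o x^+_0)$.
\end{prop}

{\it Proof.} Write $f=x^-_0$ and $e=x^+_0$. By Lemma \ref{shape}, the map
$1\o\chi\o1$ sends $K_L$ and $K_R$ to
\[
\bar K_L=-(x^-_1-wf)\o e,\qquad \bar K_R=-f\o(x^+_1-we).
\]
The relations $[x^+_1,e]=e^2$ and $[x^-_1,f]=-f^2$ give
\[
[\bH_1,f^k\o e^k]=k\,\bigl(f^k\o x_1^+e^{k-1}-f^{k-1}x^-_1\o e^k\bigr).
\]
Hence $X=\exp(f\o e)$ satisfies $(\bH_1+\bar K_R)X=X(\bH_1+\bar K_L)$. So
does $(1\o\chi\o1)\Phi$, and Lemma \ref{uniq} applies. \qs

\end{document}
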